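\documentclass[10pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bH}{\mathbb H}
\newcommand{\E}{\mathop{\mathbb E}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Or}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\bx}{\mathbf x}
\newcommand{\mm}{\mathbf m}
\newcommand{\g}{\gamma}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{Hypotenuses with Two Prime Factors in Thin Orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

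\begin{abstract}
Let $\Or$ be an orbit of Pythagorean triples under a finitely generated group whose critical exponent exceeds $13/14=0.928\ldots$. Barring a local obstruction, we show that the triples in $\Or$ whose hypotenuse is a product of exactly two primes are Zariski dense in the cone. Almost every prime $p\equiv1\pmod4$ occurs as the larger factor. The best published bound was four prime factors, for exponents above $0.984$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Affine Sieve and Thin Hypotenuses}

Let $Q(\bx)=x^2+y^2-z^2$, let $\Gamma<\SO_Q(\Z)$ be finitely generated and non-elementary, and let $\Or=\bx_0\Gamma$ be the orbit of a non-zero integer point on the cone $Q=0$. We call $|z|$ the hypotenuse of $\bx$. The critical exponent $\delta$ is the abscissa of convergence of $\sum_{\g\in\Gamma}\|\g\|^{-s}$, and the orbit is thin when $\delta<1$.

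By the affine sieve of Bourgain, Gamburd and Sarnak \cite{BGS1}, there is a number $R$ such that the hypotenuse has at most $R$ prime factors on a Zariski dense subset of $\Or$. One expects $R=1$ under the following local condition.

\begin{Def}
The orbit $\Or$ is \emph{admissible} if for every $q\ge2$ it contains a triple whose hypotenuse is coprime to $q$.
\end{Def}

Explicit values of $R$ were found by Kontorovich and Oh, and lowered by Hong and Kontorovich \cite{HK}, by Bourgain and Kontorovich, and by Ehrman.

\begin{thm}[\cite{KO,BK2,Eh}]
For an admissible orbit one may take
$$
R=\begin{cases}
14&\text{if }\delta>0.9992\quad\text{\cite{KO}},\\
4&\text{if }\delta>1-10^{-17}\quad\text{\cite{BK2}},\\
4&\text{if }\delta>0.984\quad\text{\cite{Eh}}.
\end{cases}
$$
The last two results are stated for groups without parabolic elements.
\end{thm}

We improve both the value of $R$ and the range of $\delta$. The precise result is Theorem \ref{main}, and it has the following consequence.

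\begin{thm}\label{intro}
Let $\Or$ be admissible and let $\delta>13/14$. Then the following hold.
\begin{enumerate}
\item The triples in $\Or$ whose hypotenuse is a product of exactly two primes are Zariski dense in the cone. In particular one may take $R=2$.
\item For all large $T$,
$$
\#\{\bx\in\Or:\ \|\bx\|<T,\ |z|=p\ell\text{ with primes }p>\ell>T^{1/4}\}\gg\frac{T^\delta}{\log T}.
$$
\end{enumerate}
\end{thm}

\begin{rmk}
The bound in (2) has the true order of magnitude, by the upper bound sieve of \cite[\S5]{KO}. No assumption is made about parabolic elements. If $\Gamma$ has none, as for Schottky groups, the one-variable sieve of \cite{Iw} is not available.
\end{rmk}

\begin{rmk}
The earlier results rest on a level of distribution. Because of the parity problem, such information alone cannot produce numbers with exactly two prime factors, so we prove a bilinear estimate instead. We do not reach the conjectured value $R=1$. Nor do we treat the area and the product of coordinates, the other two functions studied in \cite{KO}.
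\end{rmk}

\subsection{A Theorem for Almost All Primes}

The larger prime factor can almost always be prescribed.

\begin{thm}\label{almost}
Let $\Or$ be admissible and let $\delta>13/14$. For all primes $p\equiv1\pmod 4$ outside a set of relative density zero, there is a prime $\ell\asymp p^{2/5}$ such that $p\ell$ is the hypotenuse of a triple in $\Or$.
\end{thm}

\subsection{A Bilinear Estimate}

A primitive triple is parametrized by a Gaussian integer whose norm is the hypotenuse. We look for products $mn$ of Gaussian primes in the resulting orbit in $\Z[i]=\Z^2$. Write a point of this orbit as $wg$, with $g$ a large element of the group. Most $n$ can likewise be written as $sh$, where $s$ is short and $h\in\SL_2(\Z)$ has the size of $g$. If $\mm$ is the matrix of multiplication by $m$, the equation $mn=wg$ becomes
$$
w=sP,\qquad P=h\,\mm\,g^{-1}.
$$
Cauchy's inequality leads to pairs $(P,P')$. We show that they are spread over a large part of the set of \emph{all} pairs of integer matrices of their size. Once the sum is extended to all pairs, the Gaussian integers disappear. What remains is the distribution of $w$ modulo the determinants $\det(s,s')$.

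Several ideas come from earlier work. Weights built from products of balls, and the passage to the ambient group after Cauchy's inequality, are from Bourgain and Kontorovich \cite{BK1,BK2}. Our bilinear sum is an analogue of the one treated by Duke, Friedlander and Iwaniec \cite{DFI} for roots of quadratic congruences. Lemma \ref{block} uses the large dimension of representations of $\SL_2(\Z/q)$, as do Sarnak and Xue \cite{SX} and Gamburd \cite{Ga}. Section \ref{high} is an elementary substitute for estimates of Dolgopyat type \cite{Na}. Lemma \ref{decay} follows Kaufman's method \cite{Ka}. The mean values in \S\ref{modelsum} are of the kind used for almost primes in narrow sectors \cite{JT}.

\subsection{Organization of the Paper}

Section \ref{back} collects the results we quote, constructs the weights, and states the main theorem. Section \ref{equi} compares the weights with a smooth model modulo $q$. Section \ref{bil} proves the bilinear estimate. Section \ref{final} evaluates the contribution of the model and deduces the theorems.

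\section{Background and More on Theorem \ref{intro}}\label{back}

From now on $\Or$ is admissible, and
$$
\eta:=1-\delta<\frac1{14},\qquad \kappa:=\frac{25}{64}.
$$
Row vectors are identified with complex numbers, matrices carry the Frobenius norm, and $e(t)=e^{2\pi it}$. A \emph{split prime} is a Gaussian integer whose norm is an odd prime.

\subsection{Passage to $\SL_2(\Z)$}

\begin{lem}\label{reduce}
There are an integer $q_0$, a finitely generated group $\Lambda<\SL_2(\Z)$ of critical exponent $\delta$, and a primitive $z_0\in\Z^2$ with $(|z_0|^2,q_0)=1$, such that:
\begin{enumerate}
\item modulo every $q$, the group $\Lambda$ has the same image as the principal congruence subgroup of level $q_0$;
\item there is an at most two-to-one map $z_0\Lambda\to\Or$ sending $z$ to a triple of hypotenuse $|z|^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Admissibility forces the triples in $\Or$ to be primitive. Up to sign and an exchange of the legs, such a triple is $(u^2-v^2,2uv,u^2+v^2)$ with $(u,v)$ primitive. Each order of the legs gives a homomorphism from the level $2$ subgroup of $\SL_2(\Z)$ onto a subgroup of finite index in $\SO_Q(\Z)$. Let $\Lambda_1,\Lambda_2$ be the two preimages of $\Gamma$. By strong approximation \cite{We}, their closures in $\SL_2(\widehat\Z)$ are open, so both contain the subgroup of some even level $q_0$. Choose a triple in $\Or$ with hypotenuse prime to $q_0$, and let $z_0$ parametrize it. Let $\Lambda$ be the level $q_0$ subgroup of the corresponding $\Lambda_i$.
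\end{proof}

By Lax and Phillips \cite{LP},
\begin{equation}\label{LP}
\#\{\g\in\Lambda:\|\g\|\le R\}\sim c_\Lambda R^{2\delta},\qquad c_\Lambda>0 .
\end{equation}

\begin{lem}
There are a basis of $\R^2$ and a constant $C_0$ such that, for large $R$, the set $\Omega(R)$ of $\g\in\Lambda$ whose entries in this basis lie in $[R/C_0,R]$ has $\asymp R^{2\delta}$ elements. We may assume that $z_0$ has positive coordinates in this basis.
\end{lem}

\begin{proof}
Take $\g_0\in\Lambda$ with an eigenvalue $\lambda>1$. Then $\g_0^r/\lambda^r$ tends to a projection $E$ of rank one, and we choose a basis in which all entries of $E$ are $1/2$. Since $\Lambda$ acts irreducibly on $\R^2$, for every matrix $A$ of norm one there are $\sigma,\sigma'\in\Lambda$ with $E\sigma A\sigma'E=tE$ and $t\ne0$. By compactness, finitely many pairs $(\sigma,\sigma')$ suffice to ensure $|t|\gg1$.

Hence, for a large fixed $r$ and every $\g\in\Lambda$, one of the matrices $\g_0^r\sigma\g\sigma'\g_0^r$ has entries of one sign and of size $\asymp\|\g\|$. If the negative sign occurs, multiply the negative matrices by a fixed one of them. The count follows from \eqref{LP}. Finally, replace $z_0$ by $\pm z_0\sigma\g_0^r$, where $z_0\sigma E\neq0$ and $r$ is large.
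\end{proof}

A row, column or matrix is \emph{positive of size $R$} if its entries in this basis are positive and $\asymp R$. For such a matrix $\g\in\SL_2(\Z)$, let $x(\g)$ and $y(\g)$ be the directions of its first row and first column in this basis. Since $\g$ preserves determinants, for a positive row $w$ and a positive column $\beta$ we have
\begin{equation}\label{dir}
\arg(w\g)=x(\g)+O(R^{-2}),\qquad \arg(\g\beta)=y(\g)+O(R^{-2}).
\end{equation}

\subsection{Spectral Gaps and Gaussian Primes}

Let $\Lambda(q)=\{\g\in\Lambda:\g\equiv I\ (q)\}$. We quote three theorems. The first combines \cite[Theorem 1]{BV} with \cite[Theorem 1.2]{BGS2}.

\begin{thm}\label{gap}
There is $\theta<\delta$ such that, for every $q\ge1$, the Laplace spectrum of $\Lambda(q)\backslash\bH$ below $\theta(1-\theta)$ consists of the simple eigenvalue $\delta(1-\delta)$.
\end{thm}

\begin{thm}[\cite{KS}]\label{KS}
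On a congruence cover of the modular surface, the non-zero Laplace spectrum is at least $\frac14-(\frac7{64})^2$.
\end{thm}

\begin{thm}[\cite{Co}]\label{PNT}
There are an absolute $c_1>0$ and a constant $c_2=c_2(q_0)>0$ with the following property. Let $D$ be a box in polar coordinates, at distance $r$ from the origin and with sides $\asymp r^{1-c_1}$. As $r\to\infty$, the sum of $\log|m|^2$ over the split primes $m\in D$ in a given invertible class modulo $q_0$ is $(c_2+o(1))\operatorname{area}(D)$.
\end{thm}

Theorem \ref{gap} is used only through a standard consequence.

\begin{lem}\label{cosets}
There is $c>0$ such that, for every Lipschitz function $F$ supported in a fixed bounded set of matrices, every $q\geq1$ and every $\sigma\in\Lambda$,
$$
\sum_{\g\in\Lambda(q)\sigma}F(\g/R)-\sum_{\g\in\Lambda(q)}F(\g/R)\ll\|F\|_{\rm Lip}R^{2\delta-c}.
$$
\end{lem}

\begin{proof}
Let $\psi\ge0$ be a bump function of mass one on $\SL_2(\R)$, supported within $\rho$ of the identity. Put $\Psi_\sigma(g)=\sum_{\g\in\Lambda(q)}\psi(\sigma^{-1}\g g)$. Unfolding gives
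$$
\int F(g/R)\langle\Psi_1,\Psi_\sigma(\cdot\, g)\rangle\,dg
=\sum_{\g\in\Lambda(q)\sigma}\iint\psi(h)\psi(h')F(h^{-1}\g h'/R)\,dh\,dh'.
$$
By \eqref{LP}, this differs from the first sum in the lemma by $O(\rho\|F\|_{\rm Lip}R^{2\delta})$. The function $\Psi_\sigma-\Psi_1$ is orthogonal to all $\Lambda$-invariant functions, and so to the representation generated by the base eigenfunction. Theorem \ref{gap} and the decay of matrix coefficients \cite{Sh} give
$$
\langle\Psi_1,(\Psi_\sigma-\Psi_1)(\cdot\,g)\rangle\ll\rho^{-O(1)}\|g\|^{2\theta'-2}
$$
for some fixed $\theta'<\delta$. The integral of this over $\|g\|\ll R$ is $\ll\rho^{-O(1)}R^{2\theta'}$. Take $\rho$ to be a small negative power of $R$.
\end{proof}

\subsection{Weights on the Orbit}

Fix a small $\ep>0$, depending on $\eta$, with $1/\ep\in\Z$. Then fix a multiple $J$ of $1/\ep^2$ that is large in terms of $\ep$ and $\Lambda$. For $Y\to\infty$ put
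$$
G=Y^{1/J},\qquad Q_0=G^{1/\ep}\le Y^\ep .
$$
Implied constants may depend on $\Or,\Gamma,\ep,J$. We write $A\lesssim B$ if $A\ll Y^{C\ep}B$ with an \emph{absolute} constant $C$. The exponent in $G^{O(1)}$ is also absolute. A quantity is \emph{negligible} if it is $O_A(Y^{-A})$ for every $A$.

For $R=G^j\le Y^7$, let $\cB_R$ be the multiset of products of $j$ elements of $\Omega(G)$. Then $\cB_{RR'}=\cB_R\cB_{R'}$ and $|\cB_R|\asymp R^{2\delta}$. For $j\ge1$ the elements of $\cB_R$ are positive of size $R$.

\begin{lem}\label{sep}
An arc of length $R^{-2}$ contains $x(\g)$ for $O(1)$ elements $\g\in\cB_R$, counted with multiplicity. An arc of length $\rho$ contains $x(\g)$ for a proportion $\ll G^2(\rho+R^{-2})^\delta$ of them. The same holds for $y(\g)$.
\end{lem}

\begin{proof}
In the standard basis, $\g$ has a row of length $\asymp R$, and its direction is $x(\g)+O(R^{-2})$ up to sign. Primitive vectors of length $\ll R$ have directions $\gg R^{-2}$ apart. So the arc determines this row, and then $\g$, up to $O(1)$ choices. By \eqref{dir} and the same argument, a product determines its last factor up to $O(1)$ choices. Multiplicities are therefore bounded, by induction.

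For the second claim, apply the first to the final segment of $\g$ in $\cB_{R'}$, where $R'\le R$ is the largest power of $G$ with $R'^2\le\max(1,1/\rho)$. Columns are treated in the same way.
\end{proof}

For a function $b$ on positive vectors, put $(b*\cB_R)(z)=\E_{\g\in\cB_R}b(z\g^{-1})$. By \eqref{dir} and Lemma \ref{sep},
\begin{equation}\label{sup}
\|b*\cB_R\|_1\le\|b\|_1,\qquad \|b*\cB_R\|_\infty\ll R^{-2\delta}\|b\|_\infty .
\end{equation}

Fix a smooth $\Upsilon\ge0$, compactly supported in the positive matrices, that equals $1$ where all entries lie in $[1/C_0,1]$. Let $\nu_{Y^\ep}$ be the distribution of $z_0\g$ when $\g\in\Lambda$ is chosen with probability proportional to $\Upsilon(\g/Y^\ep)$. For a power $U\ge Y^\ep$ of $G$, set
$$
\nu_U=\nu_{Y^\ep}*\cB_{U/Y^\ep},\qquad \nu=\nu_{Y^7}.
$$
Then $\nu_U$ is a probability measure on points of $z_0\Lambda$ that are positive of size $U$. The proof of Lemma \ref{sep} also applies to the first factor, so
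\begin{equation}\label{nusup}
\|\nu_U\|_\infty\ll U^{-2\delta}.
\end{equation}

\subsection{Statement of the Main Theorem}

For a function $f$ supported on $|z|\asymp Y^7$, put
$$
\cR(f;n)=\sum_{m\text{ split prime}}f(mn)\log|m|^2 .
$$

\begin{thm}\label{main}
There is $c_0>0$ such that the following holds as $Y\to\infty$, uniformly for $Y^{10-\ep}\le Z\le Y^{10}$. For all but $o(Z/\log Z)$ of the split primes $n$ with $Z<|n|^2\le2Z$,
$$
\cR(\nu;n)=\frac{c_0+o(1)}{|n|^2}.
$$
\end{thm}

Below, $n$ always lies in this range. The variable $m$ runs over the split primes in a fixed range $|m|^2\asymp Y^{14}/Z$, wide enough to contain all non-zero terms.

\section{Equidistribution Modulo $q$}\label{equi}

\subsection{Functions on Primitive Vectors}

Let $V_q$ be the set of primitive vectors modulo $q$, with the uniform probability measure. Note that $|V_q|\asymp q^2$. We have
$$
L^2(V_q)=\bigoplus_{d\mid q}\cH_d,
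$$
where $\cH_d$ consists of the functions on $V_d$ orthogonal to all functions of level properly dividing $d$. Let $\Pi$ be the projection onto the summands with $d>Q_0$.

The group $\SL_2(\Z)$ acts by $(f|\g)(y)=f(y\g^{-1})$. For a Dirichlet character $\chi$ modulo $q$, let $f_\chi$ be the component of $f$ satisfying $f_\chi(\lambda y)=\chi(\lambda)f_\chi(y)$. The maps $\Pi$, $f\mapsto f|\g$ and $f\mapsto f_\chi$ commute.

For a finitely supported function $b$ on primitive vectors and a real column $\beta$, define $\widehat b(\beta)\in L^2(V_q)$ by
$$
\widehat b(\beta)(y)=|V_q|\sum_{w\equiv y\,(q)}b(w)e(w\beta).
$$
Its component in $\cH_d$ is the same for all multiples $q$ of $d$. Moreover
\begin{equation}\label{conv}
\widehat{b*\cB_R}(\beta)=\E_{\g\in\cB_R}\widehat b(\g\beta)|\g .
\end{equation}
Throughout this section $q\le Y^{2+4\ep}$.

\begin{lem}\label{triv}
Let $b$ be supported on primitive vectors of length $\ll U$, and put $L=\|b\|_1\|b\|_\infty$. Then
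$$
\|\widehat b(\beta)\|^2\ll L(q^2+U^2),\qquad
\|\widehat b(\beta)_\chi\|^2\lesssim L(q+U^2),
$$
and for every $B>0$,
$$
\int_{|\beta|\le B}\|\widehat b(\beta)\|^2d\beta\ll L(1+q^2B^2).
$$
\end{lem}

\begin{proof}
A class modulo $q$ contains $\ll1+U^2/q^2$ points of the support, which gives the first bound.

For the second, let $\mu(l)$ be the mass of $|b|$ on the line $l\in\mathbb P^1(\Z/q)$. Then $\|\widehat b(\beta)_\chi\|^2\le|\mathbb P^1(\Z/q)|\sum_l\mu(l)^2$. Two primitive vectors on $l$ have determinant divisible by $q$, so their directions are $\gg q/U^2$ apart unless they agree up to sign. Thus $\mu(l)\ll\|b\|_\infty(1+U^2/q)$.

For the third, majorize the disc by a non-negative function whose Fourier transform is $O(B^2)$ and is supported in the disc of radius $1/B$. The integral is then $\ll q^2B^2\sum|b(w)b(w')|$, summed over $w\equiv w'\ (q)$ with $|w-w'|\le1/B$.
\end{proof}

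\begin{lem}\label{block}
Let $d>Q_0$ and $|c(\g)|\le1$. On $\cH_d$, the operator $f\mapsto\E_{\g\in\cB_{Q_0}}c(\g)f|\g$ has norm $\ll Q_0^{\eta-\kappa}$.
\end{lem}

\begin{proof}
It suffices to treat an irreducible constituent $V$ of $\cH_d$. We first recall why $\dim V\gg d^{9/10}$. Let $v=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. For $p^e\,\|\,d$, the kernel of $\SL_2(\Z/p^e)\to\SL_2(\Z/p^{e-1})$ has no invariant vector in $\cH_{p^e}$, and it is generated by conjugates of $v^{p^{e-1}}$. Since $V$ is a tensor product over these prime powers, $v$ has an eigenvalue $e(r/d)$ on $V$ with $(r,d)=1$. Conjugation by diagonal matrices gives the eigenvalues $e(rt^2/d)$ for all units $t$.

Let $f,f'\in V$ be unit vectors, and put $u=f\otimes\bar f$ and $u'=f'\otimes\bar f'$. By Cauchy's inequality and positivity,
\begin{equation}\label{amb}
\Big|\E_\g c(\g)\langle f|\g,f'\rangle\Big|^2\ll Q_0^{-2\delta}\sum_{\substack{\g\in\SL_2(\Z)\\ \|\g\|\ll Q_0}}\langle u|\g,u'\rangle .
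\end{equation}
By Schur's lemma, the invariant parts of $u$ and $u'$ have norm $(\dim V)^{-1/2}$.

Fix a bump function $\psi\ge0$ near $i\in\bH$, and put $\Psi_u(z)=\sum_{\g\in\SL_2(\Z)}\psi(\g z)\,u|\g$. Let $\mathcal K$ be the operator that integrates over hyperbolic balls of radius $2\log Q_0+C$, with $C$ a large constant. Every $\langle u|\g,u'\rangle$ is non-negative. So by unfolding, the sum in \eqref{amb} is
$$
\ll\int_{\SL_2(\Z)\backslash\bH}\langle\mathcal K\Psi_u,\Psi_{u'}\rangle .
$$
The coordinates of $\Psi_u$ are functions on the congruence cover of level $d$. The norm of $\Psi_u$ is $O(1)$, and its mean is a constant multiple of the invariant part of $u$. On constants, $\mathcal K$ has norm $\ll Q_0^2$. On their orthogonal complement it has norm $\ll Q_0^{1+7/32}=Q_0^{2-2\kappa}$, by Theorem \ref{KS}. Hence \eqref{amb} is
$$
\ll Q_0^{2\eta}\big((\dim V)^{-1}+Q_0^{-2\kappa}\big)\ll Q_0^{2\eta-2\kappa}.\qedhere
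$$
\end{proof}

\begin{lem}\label{contract}
Let $b$ be supported on primitive vectors that are positive of size $U$. Let $R\le Y^2$ be a power of $G$, and let $|\beta|\ll G^3/(UR)$. Then
$$
\|\Pi\,\widehat{b*\cB_R}(\beta)\|\lesssim R^{\eta-\kappa}\sup_{\beta'}\|\widehat b(\beta')\|.
$$
The same holds for the $\chi$-components of both sides.
\end{lem}

\begin{proof}
Write $R=Q_0^jR'$ with $1\le R'<Q_0$, and factor $\g=\g_1\cdots\g_{j+1}$ accordingly. Regard $e(w\g_1\cdots\g_{j+1}\beta)$ as a function of the $4j+6$ bounded variables $w/U$, $\g_i/Q_0$ $(i\le j)$ and $\g_{j+1}/R'$. Its derivatives of order $r$ are $O(G^{3r})$.

Insert a smooth cutoff and apply Fourier inversion. This writes the function as a superposition of products $e(w\beta')\prod_ic_i(\g_i)$ with $|c_i|=1$, of total mass $\ll G^{3(4j+6)}$. The mass is $\lesssim1$ because $G^j\le R^\ep$. Now apply Lemma \ref{block} to each of the first $j$ factors.
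\end{proof}

\subsection{A Smooth Model}

Fix $\varphi\in C_c^\infty(\R^2)$ with integral one and with vanishing moments of orders $1,\dots,2J$. Put $\rho=Y^2G^{-4}$ and $\varphi_0(\xi)=\rho^{-2}\varphi(\xi/\rho)$. Let $k_d$ be the reproducing kernel of $\cH_d$, so that $|k_d|\le d^2$. Define
$$
A_d(\xi,y)=\sum_w\nu_{Y^2}(w)\varphi_0(\xi-w)k_d(y,w),\qquad
\omega(\xi)=\sum_w\nu_{Y^2}(w)\varphi_0(\xi-w).
$$
For primitive $w$ put
$$
\nu^*(w)=\zeta(2)\sum_{d\le Q_0}A_d(w,w),\qquad
\nu^\sharp(w)=\zeta(2)|V_{q_0}|\,\omega(w)\,\mathbf 1_{w\equiv z_0\,(q_0)},
$$
and let both vanish elsewhere. Thus $\nu^\sharp$ is the part of $\nu^*$ with $d\mid q_0$. Both functions are supported on positive vectors of size $Y^2$, and $|\nu^*|\lesssim Y^{-4}$. Finally, put
$$
a_0=\nu_{Y^2}-\nu^*,\qquad a=a_0*\cB_Y .
$$
By \eqref{sup} and \eqref{nusup},
\begin{equation}\label{anorm}
\|a_0\|_1\lesssim1,\qquad \|a_0\|_\infty\lesssim Y^{-4\delta},\qquad \|a\|_2^2\lesssim Y^{-6\delta}.
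\end{equation}

\begin{lem}\label{model}
With $c$ as in Lemma \ref{cosets}, the following hold.
\begin{enumerate}
\item $\|\nu^*-\nu^\sharp\|_1\ll Y^{-c\ep/2}$.
\item If $|\beta|\ll G^3Y^{-2}$, then $\|(1-\Pi)\widehat a_0(\beta)\|\lesssim Y^{-2}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $d\nmid q_0$. By Lemma \ref{reduce}(1), the orbits of $\Lambda$ on $V_{dq_0}$ are the fibres over $V_{q_0}$. So $\cH_d$ has no $\Lambda$-invariant vector.

In the definition of $A_d$, write $w=z_0\g h$, where $\g$ is the factor weighted by $\Upsilon$, and fix $h$. The values $k_d(y,z_0\g h)$ sum to zero over the at most $d^3$ cosets of $\Lambda(d)$. As a function of $\g/Y^\ep$, the weight $\Upsilon(\g/Y^\ep)\varphi_0(\xi-z_0\g h)$ has Lipschitz norm $\ll G^{12}Y^{-4}$. Lemma \ref{cosets} gives $A_d\ll d^5G^{12}Y^{-4-c\ep}$. Hence $\|\nu^*-\nu^\sharp\|_1\ll Q_0^6G^{12}Y^{-c\ep}$, which suffices for large $J$.

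(2) Let $F$ be supported in $|\xi|\ll Y^2$, with $|F|\lesssim Y^{-4}$ and $|\nabla F|\lesssim Y^{-6}$. For $r\le Q_0^2$ and $y\in V_r$, M\"obius inversion gives
$$
\Big|\zeta(2)|V_r|\sum_{\substack{w\text{ primitive}\\ w\equiv y\,(r)}}F(w)-\int F\Big|\lesssim Y^{-2}.
$$
Apply this with $F(\xi)=A_{d'}(\xi,y)e(\xi\beta)$ and $r=dd'$, for $d,d'\le Q_0$. Up to an error $\lesssim Y^{-2}$, the $\cH_d$-component of $\widehat{\nu^*}(\beta)$ is then that of $\widehat\nu_{Y^2}(\beta)$ multiplied by $\int\varphi_0(\xi)e(\xi\beta)\,d\xi$. This integral is $1+O(G^{-2J})=1+O(Y^{-2})$, by the vanishing of the moments.
\end{proof}

\subsection{Low Frequencies}

Define a norm on $L^2(V_q)$ by $\mathcal N(f)^4=\sum_\chi\|f_\chi\|^4$. Then
$$
\mathcal N(f)^4\le\|f\|^2\max_\chi\|f_\chi\|^2\le\|f\|^4 .
$$

\begin{prop}\label{low}
Let $R\le Y$ be a power of $G$, and let $|\beta|\le G^3/(Y^2R)$. Then
$$
\mathcal N\big(\widehat{a_0*\cB_R}(\beta)\big)^4\lesssim R^{4\eta-4\kappa}.
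$$
\end{prop}

\begin{proof}
By \eqref{conv} and Lemma \ref{model}(2), the image under $1-\Pi$ has norm $\lesssim Y^{-2}$, which is acceptable. The image under $\Pi$ is $f-f^*$, where
$$
f=\Pi\,\widehat\nu_{Y^2R}(\beta),\qquad f^*=\Pi\,\widehat{\nu^**\cB_R}(\beta).
$$
Lemmas \ref{triv} and \ref{contract}, with $U=Y^2$, give
$$
\|f^*\|^2\lesssim R^{2\eta-2\kappa},\qquad \|f\|^2\lesssim Y^{4\eta}R^{2\eta-2\kappa}.
$$
We can also write $\nu_{Y^2R}=\nu_Y*\cB_{YR}$. The same lemmas with $U=Y$ give $\|f_\chi\|^2\lesssim Y^{2\eta}(YR)^{2\eta-2\kappa}$. Therefore $\mathcal N(f)^4\lesssim Y^{8\eta-2\kappa}R^{4\eta-4\kappa}$, and $8\eta<2\kappa$.
\end{proof}

\subsection{High Frequencies}\label{high}

\begin{lem}\label{orth}
Let $b$ be supported on primitive vectors that are positive of size $U\le Y^3$, with $\|b\|_1\lesssim1$. Let $S\le Y$ be a power of $G$. Let $F\ge0$ be integrable, with Fourier transform negligible for $|\xi|\ge U/S$. Then, up to a negligible error,
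$$
\int F(\beta)\|\widehat{b*\cB_S}(\beta)\|^2d\beta\ll S^{-4\delta}\int\sum_{\g\in\cB_S}F(\g^{-1}\beta)\,\|\widehat b(\beta)\|^2d\beta .
$$
The same holds for $\chi$-components.
\end{lem}

\begin{proof}
Insert \eqref{conv} and expand the square. The term indexed by $(\g,\g')$ is a combination of the integrals $\int F(\beta)e((w\g-w'\g')\beta)\,d\beta$. Since $|w\g|\asymp US$, it is negligible unless $x(\g)-x(\g')\ll S^{-2}$. By Lemma \ref{sep}, this leaves $O(1)$ choices of $\g'$ for each $\g$. Bound the remaining terms by the diagonal ones, and substitute $\beta\mapsto\g^{-1}\beta$.
\end{proof}

We can now prove the estimate for which this section was designed.

\begin{thm}\label{energy}
For $Y^\ep\le q\le Y^{2+4\ep}$, put
$$
E_\chi=Y^6\int_{|\beta|\le Y^{\ep-1}/q}\|\widehat a(\beta)_\chi\|^2\,d\beta .
$$
Then
$$
\sum_{\chi\,(q)}E_\chi^2\lesssim Y^{4\eta}q^{-2\kappa}+Y^{12\eta}q^{2\eta-2}.
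$$
\end{thm}

\begin{proof}
We omit negligible errors. Let $S\ge G$ be the least power of $G$ with $S^2\ge Y^{2+\ep}/q$. Then $S\le Y$. Put
$$
R=Y/S,\qquad U=Y^2R,\qquad a_1=a_0*\cB_R .
$$
Thus $a=a_1*\cB_S$ and $q\lesssim R^2\lesssim q$.

Apply Lemma \ref{orth} with a bump function $F$ of radius $\asymp GS^2/Y^3$. This gives
\begin{equation}\label{first}
E_\chi\ll S^{2\eta}U^2\int_{\mathcal D}\|\widehat a_1(\beta)_\chi\|^2d\beta,\qquad
\mathcal D=\bigcup_{\g\in\cB_S}\g\operatorname{supp}F .
\end{equation}
The set $\g\operatorname{supp}F$ has diameter $\ll GS^2/U$, and it lies within $O(G/U)$ of the line of direction $y(\g)$. Split the right side of \eqref{first} as $E_\chi'+E_\chi''$, according as $|\beta|\le G^3/U$ or not. By Cauchy's inequality and Proposition \ref{low},
$$
\sum_\chi E_\chi'^2\lesssim S^{4\eta}R^{4\eta-4\kappa}\lesssim Y^{4\eta}q^{-2\kappa}.
$$

For the other part, let $\cC(W)$ be the set of columns $\beta$ such that $\pm\beta$ is positive of size $|\beta|$ and
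$$
G^3/W\ll|\beta|\ll GS^2/W .
$$
The constants here will be enlarged a bounded number of times. The range of integration in $E_\chi''$ lies in $\cC(U)$.

Let $b$ be as in Lemma \ref{orth}, supported on vectors of size $W$. Majorize $\cC(WG)$ by a function $F_1$ that is smooth at scale $G^2/W$ and is supported in a slightly larger set of the same kind. Its Fourier transform is negligible for $|\xi|\ge W/G$. The sets $\g\operatorname{supp}F_1$, for $\g\in\cB_G$, lie in $\cC(W)$. They have bounded overlap, by \eqref{dir} and Lemma \ref{sep}. So Lemma \ref{orth} gives
$$
\int_{\cC(WG)}\|\widehat{b*\cB_G}(\beta)\|^2d\beta\ll G^{-4\delta}\int_{\cC(W)}\|\widehat b(\beta)\|^2d\beta .
$$
We use this at most $J$ times to remove all of $\cB_R$ from $a_1$. On $\cC(Y^2)$ we have $q|\beta|\lesssim1$. Hence Lemma \ref{triv} and \eqref{anorm} give
$$
\sum_\chi E_\chi''\ll S^{2\eta}U^2R^{-4\delta}\int_{\cC(Y^2)}\|\widehat a_0(\beta)\|^2d\beta
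\lesssim S^{2\eta}U^2R^{-4\delta}Y^{-4\delta}=Y^{6\eta}R^{2\eta-2}.
$$
Squaring gives the second term.
\end{proof}

\section{Proof of the Bilinear Estimate}\label{bil}

\subsection{An Average over All Integer Matrices}

Let $\cS$ be the set of primitive vectors $s$ with $Y^{1-2\ep}\le|s|\le Y^{1+2\ep}$, and let $D=Y^{2+2\ep}$. For integer $2\times2$ matrices $P,P'$, put
$$
B(P,P')=\sum_{s\in\cS}a(sP)\overline{a(sP')}.
$$

\begin{prop}\label{HS}
We have
$$
\sum_{\|P\|,\|P'\|\le D}|B(P,P')|^2\lesssim Y^{12\eta-6}+Y^{4\eta-4\kappa-4}.
$$
\end{prop}

\begin{proof}
Insert Gaussian weights and open the square. The left side is $\ll\sum_{s,s'\in\cS}|r(s,s')|^2$, where
$$
r(s,s')=\sum_Pe^{-\pi\|P\|^2/D^2}a(sP)\overline{a(s'P)} .
$$
By symmetry we may assume that $q=\det(s,s')\ge0$.

\emph{Small determinants.} If $sP$ is given, each column of $P$ is determined up to a multiple of a primitive vector of length $|s|$. So by \eqref{anorm},
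$$
r(s,s)\ll\|a\|_2^2D^2/|s|^2\lesssim Y^{6\eta-4}.
$$
By Cauchy's inequality the same bound holds for every $r(s,s')$. There are $\lesssim Y^2$ pairs with $q<Y^\ep$, and they contribute $\lesssim Y^{12\eta-6}$.

\emph{Large determinants.} Fix $q\ge Y^\ep$. We have $s'\equiv\lambda s\ (q)$ for a unit $\lambda$. The map $P\mapsto(sP,s'P)$ is a bijection onto the pairs $(w,w')$ with $w'\equiv\lambda w\ (q)$. In the formula
$$
e^{-\pi\|P\|^2/D^2}=D^4\int e^{-\pi D^2\|\Xi\|^2}e(\operatorname{tr}\Xi P)\,d\Xi,
$$
substitute $\Xi=\beta s-\beta's'$, which has Jacobian $q^2$. Let $\tau=s'/s\in\bH$, the quotient being taken in $\mathbb C$. We obtain
$$
r(s,s')=\sum_{\chi\,(q)}\bar\chi(\lambda)\,r_\chi(\tau),
$$
where
\begin{align*}
r_\chi(\tau)&=\frac{D^4q^2}{|V_q|}\iint K_\tau(\beta,\beta')\,\langle\widehat a(\beta)_\chi,\widehat a(\beta')_\chi\rangle\,d\beta\,d\beta',\\
K_\tau(\beta,\beta')&=\exp\Big(-\frac{\pi D^2q\,|\beta-\tau\beta'|^2}{\operatorname{Im}\tau}\Big).
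\end{align*}

The points $\tau=s'/s$ satisfy $|\tau|\le Y^{4\ep}$ and $\operatorname{Im}\tau=q/|s|^2$. Cover them by $\lesssim Y^2/q$ hyperbolic balls of radius one, each containing such a point. On one of these balls the exponent of $K_\tau$ is comparable to $-D^2\|\beta s-\beta's'\|^2$. It follows that:
\begin{itemize}
\item the integral of $K_\tau^{1/2}$ in either variable is $\ll Y^{-6}$;
\item the region where $|\beta|$ or $|\beta'|$ exceeds $Y^{\ep-1}/q$ contributes negligibly;
\item the hyperbolic derivatives of $K_\tau$ in $\tau$, of order at most two, are $\ll K_\tau^{1/2}$.
\end{itemize}
By Schur's test, $r_\chi$ and these derivatives of it are $\lesssim Y^{-4}E_\chi$ on the ball, up to a negligible error. Sobolev's inequality and the orthogonality of characters now give
$$
\sum_\lambda\ \sup_{\tau\in\text{ball}}\Big|\sum_\chi\bar\chi(\lambda)r_\chi(\tau)\Big|^2\lesssim qY^{-8}\sum_\chi E_\chi^2 .
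$$

For fixed $q$ and $\lambda$, each ball contains $s'/s$ for only $O(1)$ pairs. Indeed, $s'=\lambda s+qs^*$ with $\det(s,s^*)=1$. So $s^*/s$ lies in the orbit $\SL_2(\Z)i$ and determines $(s,s^*)$ up to units, and $z\mapsto\lambda+qz$ is an isometry of $\bH$.

The pairs of determinant $q$ therefore contribute $\lesssim Y^{-6}\sum_\chi E_\chi^2$. Insert Theorem \ref{energy} and sum over $q\le Y^{2+4\ep}$.
\end{proof}

\subsection{From Gaussian Integers to Matrices}

Call a split prime $n$ \emph{good} if $n=sh$ with $h\in\SL_2(\Z)$ and
$$
\|h\|\le Y^{4+\ep},\qquad |s|\le Y^{\ep-4}|n| .
$$
In that case $s\in\cS$.

\begin{lem}\label{good}
All but $O(ZY^{-2\ep})$ of the $n$ are good.
\end{lem}

\begin{proof}
Consider the unimodular lattice of points
$$
\Big(\frac{Y^4\det(n,v)}{|n|},\ \frac{\langle n,v\rangle}{Y^4|n|}\Big),\qquad v\in\Z^2 .
$$
If it has a basis of vectors shorter than $Y^\ep/2$, the corresponding $v$ form the rows of a suitable $h$. Otherwise it has a non-zero vector of length $\ll Y^{-\ep}$. Then there is a primitive $v$ with $|v|\ll Y^{4-\ep}$ and $\det(n,v)\ll Y^{-4-\ep}Z^{1/2}$. Each such $v$ accounts for $\ll ZY^{-4-\ep}/|v|$ values of $n$. Sum over $v$.
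\end{proof}

\begin{thm}\label{typeII}
Put $\cB=\cB_{Y^4}$. Then
$$
\Big(\sum_{n\text{ good}}|\cR(a*\cB;n)|\Big)^2\lesssim Y^{14\eta-1}+Y^{10\eta-2\kappa}.
$$
\end{thm}

Both exponents are negative when $\eta<1/14$. The first is the source of the constant $13/14$.

\begin{proof}
Let $n=sh$ be good, let $g\in\cB$, and suppose that $a(w)\ne0$ for $w=(mn)g^{-1}$. Then $w=sP$ with $P=h\mm g^{-1}$, and we claim that $\|P\|\le D$. A row of $h$ has the form $(t_1+it_2)n$, with real $t_1\ll Y^{-1+3\ep/2}$ and $t_2\ll Y^{-9+3\ep/2}$. The corresponding row of $P$ is $t_1w+t_2(imn)g^{-1}$. Since $|w|\asymp Y^3$, $|mn|\asymp Y^7$ and $\|g\|\asymp Y^4$, the claim follows.

Call $(h,m,g)$ \emph{reduced} if $\|h\mm g^{-1}\|\le D$. Since $\det P=|m|^2\gg Y^4$, reduced triples have $\|P^{-1}\|\lesssim Y^{-2}$. The quotient of two matrices $P$ thus has norm $\lesssim1$. Consequently,
\begin{equation}\label{det}
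\text{in a reduced triple, $m$ and one of $h,g$ determine the other up to $\lesssim1$ choices.}
\end{equation}

Apply Cauchy's inequality in $n$, extend the sum to all $h$ and all $s\in\cS$, and open the square. The left side of the theorem is
\begin{equation}\label{CS}
\lesssim\frac{Y^{10}}{|\cB|^2}\sum|B(P,P')|,\qquad P=h\mm g^{-1},\quad P'=h\mm'g'^{-1},
\end{equation}
where the sum is over pairs of reduced triples $(h,m,g)$ and $(h,m',g')$.

\emph{Terms with $|m|=|m'|$.} By \eqref{det}, their sum is $\lesssim\sum_{(h,m,g)}\sum_s|a(sP)|^2$. Given $g$ and $w=sP$, the prime $m$ divides $wg$, so there are $\lesssim1$ choices for $m$, $h$ and $s$. These terms contribute
$$
\lesssim Y^{10}|\cB|^{-1}\|a\|_2^2\lesssim Y^{14\eta-4}
$$
to \eqref{CS}.

\emph{Terms with $|m|\ne|m'|$.} Let $N(P,P')$ be the number of these terms with given $P,P'$. We claim that
\begin{equation}\label{mult}
\sum N(P,P')\lesssim|\cB|^2,\qquad \sum N(P,P')^2\lesssim|\cB|^2 .
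\end{equation}

For the first bound, fix $g,g'$ and a positive unit vector $v$. Then $(vg)\,m'/m=v'g'$, where $v'=vP^{-1}P'$ has length $\lesssim1$. This vector has length $\gtrsim Y^4$, so its direction is within $\lesssim Y^{-8}$ of $x(g')$, up to sign. Hence $\arg(\bar mm')$ lies in two arcs of length $\lesssim Y^{-8}$ determined by $g,g'$. But $\bar mm'$ is primitive and has length $\lesssim Y^4$. So there are $\lesssim1$ choices for it, hence for $m,m'$, and hence for $h$.

For the second bound, note that $P,P'$ determine $|m|,|m'|$. Up to a bounded factor, it therefore suffices to count the solutions in reduced triples of
$$
h_1\mm g_1^{-1}=h_2\mm g_2^{-1},\qquad h_1\mm'g_1'^{-1}=h_2\mm'g_2'^{-1}.
$$
With $\sigma=h_2^{-1}h_1$, these equations read
$$
g_2^{-1}g_1=\mm^{-1}\sigma\mm,\qquad g_2'^{-1}g_1'=\mm'^{-1}\sigma\mm' .
$$
Any integer matrix $\sigma$ acts by $z\mapsto(uz+v\bar z)/2$, for some $u$ and $v=v(\sigma)$ in $\Z[i]$. Conjugation by $\mm$ replaces $v$ by $vm/\bar m$. Since both conjugates above are integral, $\bar m\bar m'$ divides $v(\sigma)$. It follows that
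$$
m\bar m'\mid v(g_2^{-1}g_1).
$$
If $v(\sigma)\ne0$, then $g_1,g_2$ determine $m,m'$ up to $O(1)$ choices, and \eqref{det} accounts for the other variables. If $v(\sigma)=0$, then $\sigma$ is one of four rotations, and the number of solutions is $\ll\sum N(P,P')$. This proves \eqref{mult}.

By \eqref{mult}, Cauchy's inequality and Proposition \ref{HS}, the terms with $|m|\neq|m'|$ contribute
$$
\lesssim Y^{10}|\cB|^{-1}\big(Y^{6\eta-3}+Y^{2\eta-2\kappa-2}\big)
$$
to \eqref{CS}. Since $|\cB|\asymp Y^{8-8\eta}$, the theorem follows.
\end{proof}

\section{Proofs of the Main Theorems}\label{final}

Every element of $\Lambda$ is congruent to $I$ modulo $q_0$. Hence, for primitive $z$,
\begin{equation}\label{sharp}
(\nu^\sharp*\cB_{Y^5})(z)=\zeta(2)|V_{q_0}|\,\mathbf 1_{z\equiv z_0\,(q_0)}\,\cA(z),
\qquad \cA(\xi):=\E_{g\in\cB_{Y^5}}\omega(\xi g^{-1}).
\end{equation}
All our products $mn$ are primitive, since $|m|\ne|n|$. The function $\cA$ is supported on $|\xi|\asymp Y^7$, with $\int\cA=1$ and $\int|\cA|\ll1$.

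Put $\psi_{k,t}(\xi)=(\xi/|\xi|)^k|\xi|^{it}$ and $\widetilde\cA(k,t)=\int\cA\,\psi_{k,t}$. Then
\begin{equation}\label{mellin}
\cA(\xi)=\frac1{(2\pi|\xi|)^2}\sum_{k\in\Z}\int_\R\widetilde\cA(k,t)\,\overline{\psi_{k,t}(\xi)}\,dt .
\end{equation}
Each logarithmic radial derivative of $\omega(\xi g^{-1})$ costs $O(G^4)$, and each angular derivative costs $O(G^4Y^{10})$. So the ranges $|t|>G^5$ and $|k|>G^5Y^{10}$ contribute negligibly.

\subsection{Decay of Angular Fourier Coefficients}

\begin{lem}\label{decay}
For $Y^\ep\le K\le G^5Y^{10}$ and $|t|\le G^5$,
$$
\sum_{K\le|k|\le2K}|\widetilde\cA(k,t)|^3\ll G^{O(1)}K^{-1/28}.
$$
\end{lem}

\begin{proof}
By \eqref{dir} and Lemma \ref{sep}, the mass of $|\cA|$ in a sector of angle $1/K$ is $\ll G^7K^{-\delta}$. Majorizing the sum over $k$ by a smooth weight gives
$$
\sum_{|k|\le2K}|\widetilde\cA(k,t)|^2\ll G^7K^\eta .
$$
Since $\eta+\eta/4-1/8<-1/28$, it remains to show that
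\begin{equation}\label{ptwise}
|\widetilde\cA(k,t)|^2\ll G^{O(1)}K^{\eta/2-1/4}\qquad(K\le|k|\le2K).
\end{equation}

Let $R$ be the largest power of $G$ with $R^4\le K/G^5$. Separate two final factors $g_1,g\in\cB_R$ from $\cB_{Y^5}$, and put $F(\theta)=\E_{g\in\cB_R}\psi_{k,t}(e^{i\theta}g)$. Then
$$
|\widetilde\cA(k,t)|^2\ll\sup_{\xi\text{ positive}}\ \E_{g_1\in\cB_R}|F(\arg\xi g_1)|^2 .
$$
The angles $\arg\xi g_1$ lie in a fixed compact arc $I$ of positive directions. There are $O(1)$ of them in each arc of length $R^{-2}$. By Sobolev's inequality on these arcs,
\begin{equation}\label{gall}
|\widetilde\cA(k,t)|^2\ll R^{2\eta}\int_I\big(|F|^2+R^{-4}|F'|^2\big)\,d\theta .
\end{equation}

Let $p_g(\theta)=|e^{i\theta}g|^2$. On $I$ we have $p_g\asymp R^2$, and the derivative of $\arg(e^{i\theta}g)$ is $1/p_g$. So the integral in \eqref{gall} is an average over $g,g'\in\cB_R$ of integrals $\int_Iu\,e^{ik\phi}$, where
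$$
\phi'=\frac{p_{g'}-p_g}{p_gp_{g'}},\qquad |u|+|u'|\ll G^{O(1)} .
$$
The quadratic form $p_{g'}-p_g$ has determinant $-H^2$, where $H^2=\|g^{-1}g'\|^2-2$. If $H>0$, factoring the form at its zeros $\theta_1,\theta_2$ gives
$$
|p_{g'}(\theta)-p_g(\theta)|\ge H\min_j|\sin(\theta-\theta_j)| .
$$
Remove arcs of length $H^{-1/2}$ around the zeros, and apply the first derivative test on the rest. The function $\phi'$ has $O(1)$ intervals of monotonicity, and $|k|\ge R^4$. Together with the trivial bound for $H\le1$, this gives
$$
\int_Iu\,e^{ik\phi}\ll G^{O(1)}\|g^{-1}g'\|^{-1/2}.
$$
Finally, $\|g^{-1}g'\|\gg1+R^2|y(g)-y(g')|$. By Lemma \ref{sep} and $\delta>1/2$, the average of $\|g^{-1}g'\|^{-1/2}$ is $\ll G^2R^{-1}$. So \eqref{gall} is $\ll G^{O(1)}R^{2\eta-1}$, which proves \eqref{ptwise}.
\end{proof}

\subsection{The Sum over the Model}\label{modelsum}

\begin{prop}\label{mainterm}
With $c_0=\zeta(2)|V_{q_0}|c_2$,
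$$
\sum_n\Big|\cR(\nu^\sharp*\cB_{Y^5};n)-\frac{c_0}{|n|^2}\Big|=o\Big(\frac1{\log Y}\Big).
$$
\end{prop}

\begin{proof}
Insert in \eqref{mellin} a smooth cutoff that equals $1$ for $|k|\le Y^\ep$ and vanishes for $|k|\ge2Y^\ep$. Call the resulting function $\cA_0$. It is an average of rotations of $\cA$ against a kernel with integral one and bounded $L^1$ norm. So it is supported on $|\xi|\asymp Y^7$, and
$$
\int\cA_0=1,\qquad\int|\cA_0|\ll1,\qquad|\nabla\cA_0|\lesssim Y^{-21}.
$$
For fixed $n$, the condition $mn\equiv z_0\ (q_0)$ places $m$ in an invertible class. Divide the $m$-plane into the boxes of Theorem \ref{PNT}. On each box $\cA_0(mn)$ varies by $\lesssim Y^{-14-2c_1}$. By \eqref{sharp}, the contribution of $\cA_0$ to $\cR$ is therefore $(c_0+o(1))/|n|^2$, uniformly in $n$. This is acceptable because $\sum_n|n|^{-2}\ll1/\log Y$.

For $\cA-\cA_0$, remove the absolute values with coefficients $\beta_n$ of modulus one. Split $m$ and $n$ into classes modulo $q_0$, and split $m$ into octants. By \eqref{mellin}, it suffices to bound
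\begin{equation}\label{tri}
G^5\sum_{K\le|k|\le2K}|\widetilde\cA(k,t)|\,|M_k|\,|N_k|
\end{equation}
for $K$ and $t$ as in Lemma \ref{decay}, where
$$
M_k=\sum_m\frac{\log|m|^2}{|m|^2}\,\overline{\psi_{k,t}(m)},\qquad
N_k=\sum_n\frac{\beta_n}{|n|^2}\,\overline{\psi_{k,t}(n)} .
$$

Primitive vectors of norm at most $X$ have directions $\gg1/X$ apart. A product of three split primes from one octant is primitive, and it arises from at most six ordered triples. Its norm is $\gg Y^{12}\gg K$. The large sieve therefore gives
$$
\sum_{|k|\le2K}|M_k|^6\ll(\log Y)^6,\qquad
\sum_{|k|\le2K}|N_k|^2\ll1+\frac KZ\ll G^5K^\ep .
$$
By H\"older's inequality with exponents $3,6,2$ and Lemma \ref{decay}, the sum \eqref{tri} is
$$
\ll G^{O(1)}K^{\ep/2-1/84}\log Y .
$$
Since $K\ge Y^\ep$, this is bounded by a negative power of $Y$ when $\ep$ is small and $J$ is large.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

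We have
$$
\nu=\nu^\sharp*\cB_{Y^5}+(\nu^*-\nu^\sharp)*\cB_{Y^5}+a*\cB_{Y^4}.
$$
Proposition \ref{mainterm} treats the first term. A Gaussian integer has $O(1)$ factorizations $mn$, so by Lemma \ref{model}(1) the second term contributes $\ll Y^{-c\ep/2}\log Y$ to $\sum_n|\cR|$. By Theorem \ref{typeII}, the third term contributes a negative power of $Y$ on the good $n$, once $\ep$ is small in terms of $\eta$. Hence
$$
\sum_{n\text{ good}}\Big|\cR(\nu;n)-\frac{c_0}{|n|^2}\Big|=o\Big(\frac1{\log Y}\Big).
$$
The theorem follows from Markov's inequality and Lemma \ref{good}.\qed

\subsection{Proofs of Theorems \ref{intro} and \ref{almost}}

If $\nu(mn)>0$, then by Lemma \ref{reduce} the orbit $\Or$ contains a triple of hypotenuse $p\ell\asymp Y^{14}$, where $p=|n|^2$ and $\ell=|m|^2$ are primes. Taking $Z=Y^{10}$ in Theorem \ref{main} gives $\ell\asymp Y^4\asymp p^{2/5}$. This proves Theorem \ref{almost}.

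For Theorem \ref{intro}, let $Y$ be a small constant multiple of $T^{1/14}$. All the triples just described then have norm less than $T$, and $p>\ell\gg T^{2/7}$. There are $\gg\log Y$ dyadic ranges of $Z$ in Theorem \ref{main}, and each contributes $\gg1/\log Y$ to $\sum_n\cR(\nu;n)$. So the products $mn$ carry $\nu$-mass $\gg1/\log Y$. By \eqref{nusup}, there are
$$
\gg Y^{14\delta}/\log Y\gg T^\delta/\log T
$$
of them, which proves (2).

A proper subvariety of the cone pulls back to a plane curve in $(u,v)$. Such a curve has $O(T^{1/2})$ integer points with $u^2+v^2\ll T$. Since $\delta>1/2$, (1) follows from (2).\qed

\end{document}
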